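\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand{\op}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Surfaces with infinite fundamental group are rigidified]{Surfaces of general type with infinite fundamental group are rigidified}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a surface of general type with infinite fundamental group has no
non-trivial automorphism homotopic to the identity. This answers Catanese's
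question, whether surfaces of general type are rigidified, for all such
surfaces, and reduces the general question to the simply connected case. No
linearity or residual finiteness of the fundamental group is assumed.

An example with $K^2=p_g=1$ shows that the statement about homotopy fails for
simply connected surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Following Catanese \cite[Definition~12]{Cat13}, one calls a compact complex
manifold $X$ {\it rigidified} if $\op{id}_X$ is its only automorphism that is
smoothly isotopic to the identity. We call $X$ {\it homotopically rigidified}
if $\op{id}_X$ is its only automorphism that is homotopic to the identity. The
second property implies the first, and both hold when $\op{Aut}(X)$ acts
faithfully on $H^*(X,\QQ)$.

Catanese asked whether all surfaces of general type are rigidified
\cite[Remark~46]{Cat13}. The question comes from moduli theory. Automorphisms
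isotopic to the identity are the stabilizers in the construction of
Teichm\"uller space, and their absence is what allows one to identify this
space locally with the Kuranishi space \cite[Theorem~45]{Cat13}.

The question has mostly been approached through the action on cohomology,
whose study for surfaces of general type goes back to Peters \cite{Pet79}. The
kernel of the action on $H^*(S,\QQ)$ has bounded order \cite{Ca04}. Cai, Liu
and Zhang \cite{CLZ13} proved that it is trivial if $q(S)\geq3$, and has order
at most two if $q(S)=2$. Liu \cite{Liu18} then showed that surfaces with $q=2$
are homotopically rigidified. For $q=1$ the kernel has order at most four
\cite{CL18}, and for $q=0$ it can have order $192$ \cite{CF26}. The action on
integral cohomology need not be faithful either \cite{Ca07, CF26}. To our
knowledge Catanese's question has remained open for both $q=1$ and $q=0$. For
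the other classes of surfaces see \cite{CatL21}.

Our main result replaces the condition $q\geq2$ by the infiniteness of the
fundamental group.

\begin{thm}\label{main}
Let $S$ be a smooth complex projective surface of general type, not
necessarily minimal. If $\pi_1(S)$ is infinite, then $S$ is homotopically
rigidified, and hence rigidified.

In particular, every irregular surface of general type is rigidified.
\end{thm}

Together with \cite[Theorem~45]{Cat13}, this solves the local moduli problem
for these surfaces when the canonical divisor is ample.

\begin{cor}
Let $S$ be a surface with ample canonical divisor and infinite fundamental
group, and let $M$ be its underlying differentiable manifold. Then the map
$\op{Def}(S)\to\mc T(M)_{[S]}$ from the Kuranishi space to the Teichm\"uller
space is a local homeomorphism.
\end{cor}

An isotopy lifts to the universal cover, so Theorem~\ref{main} also gives the
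following reduction.

\begin{cor}
If a surface of general type is not rigidified, then its universal cover is a
(compact) surface of general type that is not rigidified. Thus Catanese's
question for surfaces is equivalent to its simply connected case.
\end{cor}

We do not settle the simply connected case. The next result shows that it
cannot be settled positively by homotopy theory, and that the hypothesis on
$\pi_1(S)$ in Theorem~\ref{main} cannot be omitted.

\begin{thm}\label{example}
There is a simply connected minimal surface of general type with $K^2=p_g=1$
that has a holomorphic involution homotopic to the identity.
\end{thm}

The main difficulty in Theorem~\ref{main} lies in the regular surfaces. They
have no Albanese map to work with, and their fundamental group may be infinite
without having any non-trivial finite quotient \cite{HW26}. We therefore work
on the universal cover. The guiding picture is a circle action on a
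four-manifold, whose orbit space has dimension three. We show that a single
periodic map homotopic to the identity already forces on $\pi=\pi_1(S)$ a part
of three-dimensional Poincar\'e duality:
\[
H^1(\pi,V)=0\ \Longrightarrow\ H_2(\pi,V)=0
\quad\text{for every $\QQ[\pi]$-module $V$.}
\]
We then show that no infinite K\"ahler group with $b_1=0$ has this property.

Several ideas are borrowed. Smith theory for homologically trivial actions on
four-manifolds was developed by Edmonds \cite{Ed89}. The use of Reznikov's
theorem \cite{Re02} to reduce to groups with property (T) follows the work of
Dimca and Suciu on three-manifold groups \cite{DS09}. The combination of
ultraproducts with the $L^1$ fixed point theorem is due to Bader and Sauer
\cite{BS24}. Rudd \cite{Ru26} used their work to show that residually finite
three-dimensional Poincar\'e duality groups do not have property (T).
Section~4 is close in spirit to his result, with a random family of geodesics
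taking the place of finite covers.

Irregular surfaces are treated in Section~2. The duality statement is proved
in Section~3, and groups with property (T) are studied in Section~4. The proofs
of Theorems~\ref{main} and \ref{example} are completed in Section~5.

\

\noindent{\bf Notations.} We write $e(M)$ for the topological Euler
characteristic of $M$, $b_i(M)$ for its Betti numbers, $\wt M$ for its
universal cover, and $M^\sigma$ for the fixed set of a self-map $\sigma$. The
irregularity and the geometric genus of a surface $S$ are $q(S)$ and $p_g(S)$.

Chains and cochains have integer coefficients unless others are indicated. The
subscript $c$ means compact support. The symbol $\ZZ_p$ stands for $\ZZ/p\ZZ$.

\section{Irregular surfaces}

A surface of general type has finite automorphism group and positive Euler
characteristic. So in proving Theorem~\ref{main} we may restrict ourselves to
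automorphisms of prime order, and the following lemma applies to them.

\begin{lem}\label{lift}
Let $M$ be a closed connected smooth manifold with $e(M)\neq0$, and let
$\pi=\pi_1(M)$. Let $\sigma$ be a diffeomorphism of prime order $p$ that is
homotopic to $\op{id}_M$. Then $\sigma$ has a lift $\wt\sigma$ to $\wt M$ with
the following properties.
\begin{itemize}
\item[(i)] $\wt\sigma$ commutes with $\pi$ and is $\pi$-equivariantly
homotopic to the identity.
\item[(ii)] The fixed set $\wt F$ of $\wt\sigma$ is the preimage of a union
$F$ of components of $M^\sigma$, and $e(F)=e(M)$.
\item[(iii)] $\wt\sigma$ has a fixed point and has order $p$.
\end{itemize}
\end{lem}

\begin{proof}
Lift a homotopy from $\op{id}_M$ to $\sigma$, starting at $\op{id}_{\wt M}$.
Its end $\wt\sigma$ satisfies (i). Hence $\wt F$ is $\pi$-invariant. Its image
$F$ is a Nielsen fixed point class of $\sigma$, so it is open and closed in
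$M^\sigma$.

The index of a fixed point class is invariant under homotopy
\cite[Chapter~I]{Ji83}. The class of $\op{id}_M$ corresponding to $F$ is all of
$M$, so $F$ has index $e(M)$. This index is also the Lefschetz number of
$\sigma$ on an invariant tubular neighbourhood of $F$, which is $e(F)$. This
proves (ii), and shows that $\wt F\neq\emptyset$. Finally, $\wt\sigma^p$ is a
deck transformation with a fixed point, so it is trivial.
\end{proof}

\begin{prop}\label{irregular}
A surface $S$ of general type with $q(S)\geq1$ is homotopically rigidified.
\end{prop}

\begin{proof}
For $q(S)=2$ this is proved in \cite{Liu18}, without assuming minimality. If
$q(S)\geq3$, an automorphism homotopic to the identity descends to an
automorphism of the minimal model acting trivially on rational cohomology. The
latter is the identity by \cite[Theorem~1.1]{CLZ13}.

Let $q(S)=1$, and let $f\colon S\to B$ be the Albanese fibration, with $B$ an
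elliptic curve. Suppose that $\sigma$ has prime order and is homotopic to the
identity. It acts trivially on $H^1(S,\CC)$ and has a fixed point, so
$f\circ\sigma=f$. A general fibre has genus at least two, so $\sigma$ acts
non-trivially on its first cohomology. Thus for some $\zeta\neq1$ the
$\zeta$-eigensheaf $\mc F\subset R^1f_*\CC$ has generic rank $k>0$.

Let $L$ be a local system of rank one on $B$. The equality $f\circ\sigma=f$
gives an action of $\sigma$ on $H^*(S,f^*L)$. A lift $\wt f\colon\wt S\to\wt B$
satisfies $\wt f\circ\wt\sigma=\wt f$, because both sides lift $f$ and agree at
a fixed point of $\wt\sigma$. So this action is the one induced by $\wt\sigma$
on $\pi_1(S)$-equivariant cochains, and it is trivial by Lemma~\ref{lift}(i).

Now take the $\zeta$-eigenspaces in the Leray spectral sequence
\[
E_2^{a,b}=H^a(B,R^bf_*\CC\otimes L)\Longrightarrow H^{a+b}(S,f^*L).
\]
The abutment, the row $b=0$ and the columns $a>2$ all vanish. It follows that
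\begin{equation}\label{van}
H^0(B,\mc F\otimes L)=H^1(B,\mc F\otimes L)=0\quad\text{for every }L.
\end{equation}
In particular, the constructible sheaf $\mc F$ has no sections with finite
support, so each stalk $\mc F_b$ injects into the nearby stalks. Since
$e(B)=0$, we obtain
\[
0\leq\dim H^2(B,\mc F)=\chi(B,\mc F)=-\sum_{b\in B}(k-\dim\mc F_b)\leq0.
\]
Therefore all stalks have dimension $k$, and $\mc F$ is a local system. As
$\pi_1(B)$ is abelian, $\mc F$ contains a local system $L^{-1}$ of rank one.
This contradicts \eqref{van}.
\end{proof}

\section{Periodic maps of four-manifolds}

\begin{thm}\label{duality}
Let $M$ be a closed connected oriented smooth four-manifold with $b_1(M)=0$,
whose fundamental group $\pi$ has one end. Assume that $M$ has a diffeomorphism
$\sigma$ of prime order $p$ which is homotopic to the identity and whose fixed
set is orientable. Then $H_2(\pi,V)=0$ for every $\QQ[\pi]$-module $V$ with
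$H^1(\pi,V)=0$.
\end{thm}

The proof needs a construction on cochains and two lemmas.

\subsection{Weights at the fixed points}\label{weights}
We have $e(M)=2+b_2(M)>0$, so Lemma~\ref{lift} provides $\wt\sigma$, $\wt F$
and $F$. Since $\sigma$ preserves the orientation, the components of $F$ are
points and closed orientable surfaces. Put $G=\langle\wt\sigma\rangle$ and
$\Lambda=\ZZ[\pi]$.

Choose a $\sigma$-invariant triangulation of $M$ in which every invariant
simplex is fixed pointwise \cite{Il78}, and lift it to $\wt M$. Let $C_*$ be
the chain complex of $\wt M$, and $C_c^*$ its complex of finitely supported
cochains. Both consist of finitely generated free $\Lambda$-modules. The space
$\wt M$ is non-compact, simply connected and has one end. Using also Poincar\'e
duality, we get
\begin{equation}\label{hc}
H^0_c(\wt M)=H^1_c(\wt M)=H^3_c(\wt M)=0,\qquad H^4_c(\wt M)=\ZZ.
\end{equation}
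For $c\in C_c^*$ let $\bar c$ be the cochain on $M$ obtained by summing over
the lifts of each simplex. This identifies $\ZZ\otimes_\Lambda C^*_c$ with the
cochain complex of $M$.

By Lemma~\ref{lift}(i), there is a $\Lambda$-linear map
$h\colon C_*\to C_{*+1}$ with
\[
\wt\sigma_*-1=\partial h+h\partial.
\]
We may assume that $h(y)=0$ for every vertex $y$ of $\wt F$. Indeed, $h(y)$ is
a $1$-cycle, hence a boundary. So there is a $\Lambda$-linear map
$k\colon C_0\to C_2$ with $\partial k(y)=h(y)$ for all such $y$. Extend $k$ by
zero to the other degrees, and replace $h$ by $h-\partial k+k\partial$.

Let $\sigma^*$ and $h^*$ be the transposes of $\wt\sigma_*$ and $h$; they
preserve $C^*_c$. Put
\[
N=1+\sigma^*+\dots+(\sigma^*)^{p-1},\qquad
\gamma=Nh^*\colon C_c^*\to C_c^{*-1}.
\]
Then $\gamma$ is $\Lambda$-linear, and
$\delta\gamma+\gamma\delta=N(\sigma^*-1)=0$. Moreover,
\begin{equation}\label{gammay}
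(\gamma\alpha)(y)=p\,\alpha(hy)=0
\quad\text{for $\alpha\in C^1_c$ and every vertex $y$ of $\wt F$.}
\end{equation}
Let $Z\subset C^2_c$ be the group of cocycles. By \eqref{hc}, for each
$\beta\in Z$ there is a unique $\varphi_\beta\in C^0_c$ with
\[
\delta\varphi_\beta=\gamma\beta.
\]
One may think of $\varphi_\beta(y)$ as an integral lift of the weight of
$\wt\sigma$ at $y$ on the line bundle with Chern class $\beta$.

Choose a vertex in each component of $F$ that is a point or a sphere, and call
these vertices $y_1,\dots,y_n$. Let $D_1,\dots,D_s$ be the spheres of $F$, with
chosen orientations, and put $r=n+s$. The remaining components of $F$ have
non-positive Euler characteristic, so
\begin{equation}\label{count}
r\geq e(F)=e(M)=b_2(M)+2.
\end{equation}
Define a homomorphism $\Psi\colon Z\to\ZZ^r$ by
\[
\Psi(\beta)=\big(\bar\varphi_\beta(y_1),\dots,\bar\varphi_\beta(y_n),\
\bar\beta(D_1),\dots,\bar\beta(D_s)\big).
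\]

\begin{lem}\label{rank}
The image of $\Psi$ has rank at least $r-1$.
\end{lem}

\begin{proof}
The equivariant cohomology with compact supports $H^*_{G,c}(\wt M)$ is the
cohomology of the double complex $K^{a,b}=C^b_c$, $a\geq0$. Its total
differential is $(\sigma^*-1)+\delta$ in the even columns and $N-\delta$ in the
odd columns. We write a cochain of total degree four as $(c_0,\dots,c_4)$, with
$c_a\in K^{a,4-a}$. The same definitions apply to $\wt F$.

\textbf{Step 1.} The restriction $H^4_{G,c}(\wt M)\to H^4_{G,c}(\wt F)$ is
surjective. Indeed, $G$ acts freely on the simplices not contained in $\wt F$.
So the cochains in $C_c^*$ vanishing on $\wt F$ form a complex of free
$\ZZ[G]$-modules. Its equivariant cohomology is the cohomology of the
subcomplex of invariants, which is zero in degree five.

\textbf{Step 2.} For $\beta\in Z$ the cochain
\[
\hat\beta=(0,\,0,\,\beta,\,h^*\beta,\,-\varphi_\beta)
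\]
is a cocycle. This follows from the identities
$\delta h^*\beta=(\sigma^*-1)\beta$, $Nh^*\beta=\delta\varphi_\beta$ and
$(\sigma^*-1)\varphi_\beta=0$. The last one holds because its left side is a
finitely supported $0$-cocycle.

We claim that the classes $[\hat\beta]$ make up the kernel of
\[
H^4_{G,c}(\wt M)\to H^4_c(\wt M)=\ZZ,\qquad [(c_0,\dots,c_4)]\mapsto[c_0].
\]
Take a cocycle representing an element of the kernel. After subtracting a
coboundary we have $c_0=0$. Since $H^3_c(\wt M)=0$, we can then also make
$c_1=0$. Now $\beta=c_2$ lies in $Z$. After subtracting $\hat\beta$ we are left
with a cocycle in the columns $a=3,4$, which is a coboundary because
$H^1_c(\wt M)=H^0_c(\wt M)=0$. This proves the claim.

\textbf{Step 3.} On $\wt F$ we have $\sigma^*-1=0$ and $N=p$. Therefore
\[
\theta(c)=\big(-\bar c_4(y_1),\dots,-\bar c_4(y_n),\
\bar c_2(D_1),\dots,\bar c_2(D_s)\big)\bmod p
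\]
vanishes on coboundaries, and defines a homomorphism
$\theta\colon H^4_{G,c}(\wt F)\to\ZZ_p^r$.

The component of $F$ containing $y_i$ is simply connected, so its preimage is a
disjoint union of copies of it. Take for $c_4$ the characteristic function of
one copy, and set the other $c_a$ equal to zero. Likewise, take for $c_2$ the
dual of one triangle lying over $D_j$, and set the other $c_a$ equal to zero.
These are cocycles on $\wt F$, and $\theta$ sends them, up to sign, to the
standard basis. Hence $\theta$ is surjective.

By Step~1 we obtain a surjection $H^4_{G,c}(\wt M)\to\ZZ_p^r$, and it sends
$[\hat\beta]$ to $\Psi(\beta)\bmod p$. By Step~2 the cokernel of $\Psi\bmod p$
is cyclic. So the image of $\Psi\bmod p$ has dimension at least $r-1$, and the
lemma follows.
\end{proof}

Put $B_i=C_c^{4-i}$, and view $B$ as a chain complex with $\partial=\delta$.
Poincar\'e duality is a $\Lambda$-linear chain homotopy equivalence
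$B\simeq C_*$. It identifies the constant function $1$ in
$H_4(\ZZ\otimes_\Lambda B)=H^0(M)$ with the fundamental class $[M]$. Since
$H_0(B)=\ZZ$ and $H_1(B)=0$, we can enlarge $B$ to a free resolution $R$ of
$\ZZ$ over $\Lambda$ by adding free summands in degrees at least three.

\begin{lem}\label{sweep}
There are a $\Lambda$-linear map $\Phi\colon R_*\to B_{*+1}$ with
$\partial\Phi+\Phi\partial=0$, a class $z\in H_3(\pi,\ZZ)$, and an integer
$m\neq0$ such that $\Phi_*(z)=m[M]$.
\end{lem}

\begin{proof}
Let $\Phi=\gamma$ on $B$, and extend by induction on the degree. If $w$ is a
new generator of degree $i\geq3$, then $\Phi(\partial w)$ is a cycle in $B_i$.
We have $H_i(B)=0$ by \eqref{hc}, so we can choose $\Phi(w)$ with
$\partial\Phi(w)=-\Phi(\partial w)$.

There is a $\beta\in Z$ such that $\bar\beta$ is a coboundary on $M$ and
$\Psi(\beta)\neq0$. Otherwise $\Psi$ would factor through a subgroup of
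$H^2(M,\ZZ)$. Its image would then have rank at most $b_2(M)\leq r-2$ by
\eqref{count}, contrary to Lemma~\ref{rank}. For this $\beta$ all the numbers
$\bar\beta(D_j)$ vanish. So $\bar\varphi_\beta(y_i)\neq0$ for some $i$.

Write $\bar\beta=\delta\bar\alpha$ with $\alpha\in C^1_c=B_3$, and
$\beta=\partial w$ with $w\in R_3$. The image of $w-\alpha$ in
$\ZZ\otimes_\Lambda R_3$ is a cycle; let $z$ be its class. Since
$\delta\Phi(w)=-\gamma\beta$, we have $\Phi(w)=-\varphi_\beta$. Thus
$\Phi_*(z)$ is the $0$-cocycle $-\bar\varphi_\beta-\overline{\gamma\alpha}$ on
$M$, which is a constant $m$. Evaluating at $y_i$ and using \eqref{gammay}, we
find $m=-\bar\varphi_\beta(y_i)\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{duality}}
Let $P$ be a bounded below complex of free $\Lambda$-modules. The augmentation
of $R$ induces an isomorphism $H_*((R\otimes P)_\pi)\cong H_*(P_\pi)$, where the
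subscript denotes coinvariants and $\pi$ acts diagonally. So a $\Lambda$-linear
cocycle $\xi\colon P_k\to V$ induces, through $\op{id}\otimes\xi$, maps
\[
\xi_*\colon H_j(P_\pi)\to H_{j-k}((R\otimes V)_\pi)=H_{j-k}(\pi,V).
\]
They are natural in $P$ and depend only on the cohomology class of $\xi$.

For $P=C_*$, the map $\xi_*$ is, up to sign, the cap product with $\xi$
followed by the natural map $H_*(M,V)\to H_*(\pi,V)$. To see this, let
$\iota\colon C_*\to R$ be a chain map lifting the identity of $\ZZ$, and let
$\Delta$ be the Alexander--Whitney map. Then $(\iota\otimes\op{id})\Delta$ is a
section of the projection $R\otimes C_*\to C_*$, and composing it with
$\op{id}\otimes\xi$ gives the formula for the cap product.

Now let $V$ be a $\QQ[\pi]$-module with $H^1(\pi,V)=0$. The map
$H_2(M,V)\to H_2(\pi,V)$ is surjective. By Poincar\'e duality, every element of
$H_2(\pi,V)$ is therefore of the form $\xi_*[M]$ for a cocycle
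$\xi\colon B_2\to V$. The composite $\xi\circ\Phi\colon R_1\to V$ is a cocycle,
and its class lies in $H^1(\pi,V)=0$. Lemma~\ref{sweep} gives
\[
m\,\xi_*[M]=\xi_*\Phi_*(z)=\pm(\xi\circ\Phi)_*(z)=0.
\]
Since $H_2(\pi,V)$ is a $\QQ$-vector space and $m\neq0$, we conclude that
$\xi_*[M]=0$.\qed

\section{Groups with property (T)}

By an {\it $L^1$-module} of a group $\pi$ we mean a real space $L^1(\Omega)$,
for some measure space $\Omega$, on which $\pi$ acts by linear isometries. We
use two known facts about a group $\pi$ with Kazhdan's property (T). First,
$H^1(\pi,\mc H)=0$ for every orthogonal representation on a Hilbert space
$\mc H$ (Delorme's theorem, \cite[Theorem~2.12.4]{BHV08}). Second, every
isometric action of $\pi$ on an $L^1$ space has a fixed point
\cite[Corollary~D]{BGM12}. In particular $H^1(\pi,V)=0$ for every $L^1$-module
$V$.

\begin{thm}\label{kazhdan}
Let $\pi$ be an infinite finitely presented group with property {\rm(T)}. Then
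there is an $L^1$-module $V$ with $H_2(\pi,V)\neq0$.
\end{thm}

Fix a finite presentation of $\pi$ whose generating set $T$ is closed under
inversion and whose relators have length at most $\lambda$. Let $Y$ be the
universal cover of the presentation complex. Its vertex set is $\pi$, with the
word metric $d$. For $g\in\pi$ and $t\in T$ it has an oriented edge $(g,t)$
from $g$ to $gt$. For a Banach $\pi$-module $V$, the group
$V\otimes_\pi C_i(Y)$ of $i$-chains is a finite sum of copies of $V$, one for
each orbit of cells. We give it the sum norm.

\begin{lem}\label{filling}
Suppose that $H_2(\pi,V)=0$ for every $L^1$-module $V$. Then there is a
constant $K>0$ with the following property. For every $L^1$-module $V$ and
every $2$-chain $\Sigma$ with coefficients in $V$, there is a $2$-chain
$\Sigma'$ with $\partial\Sigma'=\partial\Sigma$ and
$\|\Sigma'\|\leq K\|\partial\Sigma\|$.
\end{lem}

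\begin{proof}
If not, then after rescaling and subtracting cycles we find $L^1$-modules $V_n$
and $2$-chains $\Sigma_n$ with coefficients in $V_n$ such that
$\|\Sigma_n\|\leq2$, $\|\partial\Sigma_n\|\to0$, and $\Sigma_n$ has distance
one from the space of $2$-cycles. Let $V$ be the Banach space ultraproduct of
the $V_n$ along a non-principal ultrafilter. It is a Banach lattice whose norm
is additive on positive elements. By Kakutani's representation theorem, it is
an $L^1$-module.

The sequence $(\Sigma_n)$ defines a $2$-cycle with coefficients in $V$. By
assumption, this cycle is a finite sum $\sum_j v_j\otimes\partial e_j$, where
$v_j\in V$ and the $e_j$ are $3$-cells of a contractible free $\pi$-complex
with $2$-skeleton $Y$. Represent each $v_j$ by a bounded sequence $(v_{j,n})$.
Then $\sum_jv_{j,n}\otimes\partial e_j$ is a $2$-cycle whose distance from
$\Sigma_n$ tends to zero along the ultrafilter. This is a contradiction.
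\end{proof}

Let $\pi$ act on a probability space $\Omega$, preserving the measure. A chain
with coefficients in $L^1(\Omega)$ is the same as an equivariant measurable
family, indexed by $\Omega$, of possibly infinite real chains on $Y$ with
integrable coefficients. Cochains with coefficients in $L^\infty(\Omega)$ are
described in the same way. We write
\[
\|c\|=\sum_e\mathbb E|c(e)|,\qquad
\langle\alpha,c\rangle=\sum_e\mathbb E\big(\alpha(e)c(e)\big),
\]
where $e$ runs over representatives of the orbits of cells. The invariance of
the measure gives
$\langle\alpha,\partial\Sigma\rangle=\langle\delta\alpha,\Sigma\rangle$.

\begin{lem}\label{poisson}
For every $\rho>0$ there are a probability space $\Omega$ with a measure
preserving action of $\pi$, a non-zero $1$-cycle $c$ with coefficients in
$L^2(\Omega)$, and a $1$-cochain $\alpha$ with coefficients in
$L^\infty(\Omega)$, such that
\[
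\langle\alpha,c\rangle\geq\tfrac12\|c\|\qquad\text{and}\qquad
\|\delta\alpha\|_\infty\leq4\lambda^3/\rho .
\]
\end{lem}

\begin{proof}
\textbf{Step 1.} We construct an invariant measure on geodesics. Let
$W\subset T^{\ZZ}$ be the set of bi-infinite words all of whose finite subwords
are geodesic. It is compact and shift-invariant, and it is non-empty because
$\pi$ is infinite. So it carries a shift-invariant probability measure $\nu$.

A pair $(g,w)\in\pi\times W$ defines a bi-infinite geodesic edge path $\ell$
with $\ell(0)=g$. The product of the counting measure and $\nu$ is invariant
under left translation by $\pi$, and under the action of $\ZZ$ by
reparametrization. The latter action is free and has a Borel fundamental
domain: enumerate $\pi$, and require $\ell(0)$ to be the earliest vertex of
$\ell$ in the enumeration. We call the elements of the quotient {\it lines}.
The space of lines inherits a $\pi$-invariant $\sigma$-finite measure $\mu$,
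and the set of lines through any given vertex has measure one.

\textbf{Step 2.} We define $\Omega$ and $c$. Let $\mu_\rho<\infty$ be the
measure of the set of lines meeting the closed ball of radius $\rho$ about the
vertex $1$. Choose $\varepsilon>0$ with $\exp(-\varepsilon\mu_\rho)\geq5/6$.
Let $\Pi$ be the Poisson process of lines with intensity $\varepsilon\mu$, and
let $\Omega$ be the space of configurations with the law of $\Pi$. Lines of
$\Pi$ are counted with multiplicity.

Let $c(e)$ be the number of lines of $\Pi$ that use the oriented edge $e$. This
is a cycle, and its coefficients are Poisson variables, hence square
integrable. The number $\kappa=\sum_{t\in T}c(1,t)$ of lines through $1$ has
mean $\varepsilon$. So $\|c\|=\varepsilon$.

\textbf{Step 3.} We define $\alpha$. For a line $\ell$, choose a
parametrization and put
\[
f_\ell(v)=\min_{j\in\ZZ}\big(j+2d(v,\ell(j))\big),\qquad v\in\pi.
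\]
The minimum exists because $\ell$ is geodesic. The function $f_\ell$ is
$2$-Lipschitz, and $f_\ell(\ell(j))=j$. Reparametrization changes it by a
constant. So the cocycle $\delta f_\ell$ depends only on the line, is bounded
by $2$, and equals $1$ on the edges of $\ell$.

For $\ell\in\Pi$ let $d_\ell(v)$ be the distance from $v$ to the union of the
other members of $\Pi$, and put
\[
\psi_\ell(v)=\min\Big\{1,\ \max\Big\{0,\
\frac{d_\ell(v)-d(v,\ell)}{\rho}\Big\}\Big\}.
\]
The function $\psi_\ell$ is $(2/\rho)$-Lipschitz. At each vertex at most one of
the $\psi_\ell$ is non-zero. For an edge $e$ with origin $o(e)$, define
\[
\alpha(e)=\sum_{\ell\in\Pi}\psi_\ell(o(e))\,\delta f_\ell(e).
\]
Then $\alpha$ is equivariant, and $|\alpha|\leq2$.

\textbf{Step 4.} We prove the two estimates. Let $D$ be a $2$-cell and $v$ a
vertex of $D$. Since each $\delta f_\ell$ is a cocycle,
\[
\delta\alpha(D)=\sum_{\ell\in\Pi}\ \sum_{e\in\partial D}
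\pm\big(\psi_\ell(o(e))-\psi_\ell(v)\big)\,\delta f_\ell(e).
\]
At most $\lambda$ lines contribute, each with at most $\lambda$ terms, and each
term is at most $4\lambda/\rho$ in absolute value. This gives the bound on
$\delta\alpha$.

Let $\mc E$ be the event that exactly one line of $\Pi$ meets the ball of
radius $\rho$ about $1$, and that this line passes through $1$. Its probability
is $\varepsilon\exp(-\varepsilon\mu_\rho)\geq5\varepsilon/6$. On $\mc E$ we
have $\kappa=1$ and $\sum_t\alpha(1,t)c(1,t)=1$. Outside $\mc E$ this sum is at
least $-2\kappa$. Hence
\[
\langle\alpha,c\rangle\geq
\op{Prob}(\mc E)-2\big(\varepsilon-\op{Prob}(\mc E)\big)\geq\varepsilon/2.
\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{kazhdan}}
Suppose that the theorem is false, and let $K$ be given by
Lemma~\ref{filling}. Take $\Omega$, $c$ and $\alpha$ from Lemma~\ref{poisson},
with $\rho>8\lambda^3K$.

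Since $H^1(\pi,L^2(\Omega))=0$, the $1$-cocycles with coefficients in
$L^2(\Omega)$ are exactly the coboundaries. Passing to orthogonal complements,
we see that the $1$-boundaries are dense in the $1$-cycles. So
$c=\lim\partial\Sigma_n$ in the $L^2$ norm, and therefore also in the $L^1$
norm. By Lemma~\ref{filling} we may replace the $\Sigma_n$ by chains with
coefficients in $L^1(\Omega)$ that satisfy
$\|\Sigma_n\|\leq K\|\partial\Sigma_n\|$. Then
\[
\tfrac12\|c\|\leq\langle\alpha,c\rangle
=\lim_{n\to\infty}\langle\delta\alpha,\Sigma_n\rangle
\leq\frac{4\lambda^3K}{\rho}\,\|c\|<\tfrac12\|c\|,
\]
a contradiction.\qed

\section{Regular surfaces}

We need two known results on the fundamental group $\pi$ of a compact K\"ahler
manifold.
\begin{itemize}
\item[(a)] If $\pi$ is infinite, then it has exactly one end
\cite{Gr89, ABR92}.
\item[(b)] If $\pi$ does not have property (T), then $H^2(\pi,\RR)\neq0$
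\cite[Main Theorem]{Re02}; see also \cite[Theorem~6.1]{DS09}.
\end{itemize}

\subsection{Proof of Theorem~\ref{main}}
By Proposition~\ref{irregular} we may assume that $q(S)=0$. Suppose that
$\pi=\pi_1(S)$ is infinite and that $S$ is not homotopically rigidified. Then
some automorphism of prime order is homotopic to the identity. Its fixed set
consists of points and complex curves, so it is orientable. By (a),
Theorem~\ref{duality} applies.

Take first $V=\RR$. Since $b_1(S)=0$, we obtain $H_2(\pi,\RR)=0$, and hence
$H^2(\pi,\RR)=0$. By (b), the group $\pi$ has property (T).

It follows that $H^1(\pi,V)=0$ for every $L^1$-module $V$. Applying
Theorem~\ref{duality} again, we find that $H_2(\pi,V)=0$ for every $L^1$-module
$V$. This contradicts Theorem~\ref{kazhdan}.\qed

\subsection{Proof of Theorem~\ref{example}}
In $\PP(1,2,2,3,3)$, with coordinates $x,y_1,y_2,z_1,z_2$, consider the surface
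\[
X\colon\quad z_1^2=y_1^3+x^4y_2,\qquad z_2^2=y_2^3+x^4y_1,
\]
and the involution $\sigma$ given by $x\mapsto-x$. The surface $X$ misses the
singular locus of the ambient space. By the Jacobian criterion, its only
singular points are the two points $x=y_i=z_i=0$, $i=1,2$. Near each of them
$X$ has the equation $z_i^2=y_i^3+x^4$, so both are of type $E_6$.

The minimal resolution $S$ of $X$ is therefore a minimal surface of general
type with $K_S^2=p_g(S)=1$ and $q(S)=0$. All such surfaces are simply connected
\cite{Cat79}. Noether's formula gives $e(S)=23$, and so $e(X)=23-12=11$.

The fixed set of $\sigma$ on $X$ consists of the curve $\{x=0\}$ and of the
nine points given by
\[
x=1,\qquad z_1=z_2=0,\qquad y_2=-y_1^3,\qquad y_1^9=y_1.
\]
The curve is the bijective image of $\PP^1$ under
$(s:t)\mapsto(0:s^2:t^2:s^3:t^3)$. Thus $e(X^\sigma)=11=e(X)$. The rational
cohomology of $X$ embeds in that of $S$, so it is concentrated in even degrees.
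By the Lefschetz formula, the trace of $\sigma$ on $H^*(X,\QQ)$ equals the
dimension of this space. Hence $\sigma$ acts trivially on it.

Near a singular point, $\sigma$ is the element $-1$ of the group $\CC^*$ acting
on $(x,y_i,z_i)$ with weights $(3,4,6)$. This connected group acts on the
minimal resolution of $\{z_i^2=y_i^3+x^4\}$, and so it preserves each
exceptional curve. It follows that $\sigma$ acts trivially on $H^2(S,\QQ)$, and
hence on the torsion-free group $H^2(S,\ZZ)$.

An orientation preserving homeomorphism of a closed simply connected
four-manifold that acts trivially on $H^2$ is topologically isotopic to the
identity (\cite[Theorem~1.1]{Qu86}, see also \cite{GGHKP}). In particular,
$\sigma$ is homotopic to $\op{id}_S$.\qed

\begin{rmk}
We do not know whether this involution is smoothly isotopic to the identity. It
is an explicit test case for what remains of Catanese's question.
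\end{rmk}

\begin{thebibliography}{GGHKP}

\bibitem[ABR92]{ABR92} D.~Arapura, P.~Bressler, M.~Ramachandran, \emph{On the
fundamental group of a compact K\"ahler manifold}, Duke Math. J. 68 (1992),
477--488.

\bibitem[BGM12]{BGM12} U.~Bader, T.~Gelander, N.~Monod, \emph{A fixed point
theorem for $L^1$ spaces}, Invent. Math. 189 (2012), 143--148.

\bibitem[BS24]{BS24} U.~Bader, R.~Sauer, \emph{Uniform waist inequalities in
codimension two for manifolds with Kazhdan fundamental group},
arXiv:2407.19783.

\bibitem[BHV08]{BHV08} B.~Bekka, P.~de la Harpe, A.~Valette, \emph{Kazhdan's
property {\rm(T)}}, Cambridge University Press, 2008.

\bibitem[Ca04]{Ca04} J.-X.~Cai, \emph{Automorphisms of a surface of general
type acting trivially in cohomology}, Tohoku Math. J. 56 (2004), 341--355.

\bibitem[Ca07]{Ca07} J.-X.~Cai, \emph{Classification of fiber surfaces of genus
$2$ with automorphisms acting trivially in cohomology}, Pacific J. Math. 232
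(2007), 43--59.

\bibitem[CL18]{CL18} J.-X.~Cai, W.~Liu, \emph{Automorphisms of surfaces of
general type with $q=1$ acting trivially in cohomology}, Ann. Sc. Norm. Super.
Pisa Cl. Sci. 18 (2018); arXiv:1308.3952.

\bibitem[CLZ13]{CLZ13} J.-X.~Cai, W.~Liu, L.~Zhang, \emph{Automorphisms of
surfaces of general type with $q\geq2$ acting trivially in cohomology}, Compos.
Math. 149 (2013), 1667--1684.

\bibitem[Cat79]{Cat79} F.~Catanese, \emph{Surfaces with $K^2=p_g=1$ and their
period mapping}, in: Algebraic geometry (Copenhagen, 1978), Lecture Notes in
Math. 732, Springer, 1979, 1--29.

\bibitem[Cat13]{Cat13} F.~Catanese, \emph{A superficial working guide to
deformations and moduli}, in: Handbook of moduli, Vol.~I, International Press,
2013, 161--215.

\bibitem[CF26]{CF26} F.~Catanese, D.~Frapporti, \emph{Cohomologically or
numerically trivial automorphisms of surfaces of general type},
arXiv:2601.18389.

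\bibitem[CatL21]{CatL21} F.~Catanese, W.~Liu, \emph{On topologically trivial
automorphisms of compact K\"ahler manifolds and algebraic surfaces}, Rend.
Lincei Mat. Appl. 32 (2021); arXiv:2012.11272.

\bibitem[DS09]{DS09} A.~Dimca, A.~Suciu, \emph{Which $3$-manifold groups are
K\"ahler groups?}, J. Eur. Math. Soc. 11 (2009), 521--528.

\bibitem[Ed89]{Ed89} A.~Edmonds, \emph{Aspects of group actions on
four-manifolds}, Topology Appl. 31 (1989), 109--124.

\bibitem[GGHKP]{GGHKP} D.~Gabai, D.~Gay, D.~Hartman, V.~Krushkal, M.~Powell,
\emph{Pseudo-isotopies of simply connected $4$-manifolds}, arXiv:2311.11196.

\bibitem[Gr89]{Gr89} M.~Gromov, \emph{Sur le groupe fondamental d'une
vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris S\'er. I Math. 308 (1989),
67--70.

\bibitem[HW26]{HW26} W.~Hu, P.~Wu, \emph{Projective surfaces with infinite
fundamental group and trivial profinite completion}, arXiv:2611.17847.

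\bibitem[Il78]{Il78} S.~Illman, \emph{Smooth equivariant triangulations of
$G$-manifolds for $G$ a finite group}, Math. Ann. 233 (1978), 199--220.

\bibitem[Ji83]{Ji83} B.~Jiang, \emph{Lectures on Nielsen fixed point theory},
Contemp. Math. 14, Amer. Math. Soc., 1983.

\bibitem[Liu18]{Liu18} W.~Liu, \emph{Surfaces of general type with $q=2$ are
rigidified}, Commun. Contemp. Math. 20 (2018); arXiv:1505.03929.

\bibitem[Pet79]{Pet79} C.~Peters, \emph{Holomorphic automorphisms of compact
K\"ahler surfaces and their induced actions in cohomology}, Invent. Math. 52
(1979), 143--148.

\bibitem[Qu86]{Qu86} F.~Quinn, \emph{Isotopy of $4$-manifolds}, J. Differential
Geom. 24 (1986), 343--372.

\bibitem[Re02]{Re02} A.~Reznikov, \emph{The structure of K\"ahler groups, I:
second cohomology}, in: Motives, polylogarithms and Hodge theory, Part~II,
International Press, 2002; arXiv:math/9903023.

\bibitem[Ru26]{Ru26} C.~G.~Rudd, \emph{Property {\rm(T)} and Poincar\'e duality
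in dimension three}, preprint, 2026.

\end{thebibliography}
\end{document}
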